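# The fully nonlinear thin obstacle problem: smooth free boundaries, a counterexample, and the exponent 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on the thin obstacle problem for convex fully nonlinear operators. If the operator is smooth at infinity and the obstacle is smooth, the regular part of the free boundary is $C^\infty$. For general convex operators there is no higher regularity: for every $\gamma>0$ we give a maximum of four linear operators and a solution whose free boundary is not $C^{1,\gamma}$ at a regular point. Finally, blow-ups at regular points have homogeneity at least $3/2$ for every convex operator.

## 1. Introduction

Throughout, $F$ is convex and uniformly elliptic with constants $\lambda,\Lambda$, and $F(0)=0$. Its recession function is $F^*(M)=\lim_{\tau\to\infty}F_\tau(M)$, where $F_\tau(M)=F(\tau M)/\tau$. Write $x=(x',x_n)$ and let $\varphi=\varphi(x')\in C^{1,1}$. We consider viscosity solutions of

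$$F(D^2u)\le 0\ \text{ in }B_1,\qquad u\ge\varphi\ \text{ on }\{x_n=0\},\qquad F(D^2u)=0\ \text{ in }B_1\setminus\mathcal C, \tag{1}$$

where $\mathcal C=\{x_n=0,\ u=\varphi\}$. The free boundary $\Gamma$ is the boundary of $\mathcal C$ in $B_1\cap\{x_n=0\}$. For $p\in\Gamma$, let $\ell_p$ be the affine function tangent to $u$ at $p$, and put

$$N(p,\rho)=\sup_{B_\rho(p)}|u-\ell_p|,\qquad u_{p,\rho}(x)=\frac{(u-\ell_p)(p+\rho x)}{N(p,\rho)}.$$

As in [RS], $p$ is *regular* if $\limsup_{\rho\to0}\rho^{-\kappa}N(p,\rho)=\infty$ for some $\kappa<2$.

### Previous results

Solutions are $C^{1,\gamma}$ on each side of the hyperplane for a small $\gamma>0$ [MS, Fe]. Ros-Oton and Serra [RS] proved that the regular set is open in $\Gamma$ and of class $C^1$.

Building on De Silva and Savin [DS2], Ros-Oton and Torres-Latorre [RT] improved this to $C^{1,\gamma}$ for a small $\gamma>0$, when $F\in C^1$ and $\varphi\in W^{3,q}$ with $q>n$. They left higher regularity as an open question. For the Laplacian, smoothness is due to [DS1, KPS].

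Colombo, Fernández-Real and Ros-Oton [CFR] treated $\varphi=0$. They proved that the blow-up at a regular point with normal $e$ is unique and homogeneous of degree $1+\alpha_F(e)\in(1,2)$. With $\alpha_F=\min_e\alpha_F(e)$, solutions are $C^{1,\alpha_F-\varepsilon}$, and $C^{1,\alpha_F}$ if $F$ is positively homogeneous. They proved $\alpha_F\ge1/2$ for rotationally invariant $F$ and left the general case open.

### New results

Call $F$ *smooth at infinity* if there are $R>0$ and an open cone $\mathcal K$ of nonzero symmetric matrices, containing $\{F^*=0\}\setminus\{0\}$, such that $F$ is $C^\infty$ on $\mathcal K\cap\{|M|>R\}$ and satisfies there

$$|D^jF(M)|\le C_j|M|^{1-j}\qquad(j\ge1).$$

Every positively homogeneous $F$ that is smooth away from $0$ has this property. So does, for example, $\operatorname{tr}M+\frac12(\sqrt{1+|M|^2}-1)$. The condition concerns large matrices because $D^2u$ is unbounded near regular points.

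**Theorem A.** *If $F$ is smooth at infinity and $\varphi\in C^\infty$, then the regular part of $\Gamma$ is a $C^\infty$ manifold of dimension $n-2$.*

No symmetry of $u$ or $F$ is assumed, and $F$ need not be homogeneous. Some smoothness of $F$ is necessary:

**Theorem B.** *Let $\frac12<\alpha<1$ and $a=-\cos\pi\alpha$. In dimension $3$, let*

$$F(M)=(1-a)\operatorname{tr}M+a\max_{\sigma\in\{\pm1\}^3}M\sigma\cdot\sigma. \tag{2}$$

*There is a solution of (1) with $\varphi=0$ for which $0$ is a regular point, the blow-up at $0$ has degree $1+\alpha$, and $\Gamma$ is not $C^{1,\gamma}$ near $0$ for any $\gamma\le1$ with $\gamma>\frac1\alpha-\alpha$.*

Since $\frac1\alpha-\alpha\to0$ as $\alpha\to1$, no Hölder exponent for the normal works for all convex operators. Adding dummy variables gives examples in every dimension $n\ge3$.

**Theorem C.** *For every $F$ and every $e$ we have $\alpha_F(e)\ge\frac12$. Equality holds if and only if, for some $c\in\mathbb R$, both functions $\pm x_n(e\cdot x'+cx_n)$ solve $F^*(D^2v)=0$. Moreover:*

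1. *For every $\gamma\in(0,\frac12)$, solutions of (1) satisfy*
$$\|u\|_{C^{1,\gamma}(\overline{B^\pm_{1/2}})}\le C(n,\lambda,\Lambda,\gamma)\big(\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^{1,1}}\big).$$
2. *If $\varphi=0$ and $F$ is positively homogeneous, then $u\in C^{1,1/2}(\overline{B^\pm_{1/2}})$.*

Theorems A and B address the question of [RT], and Theorem C answers that of [CFR]. By Theorems B and C, the possible homogeneities at regular points fill exactly $[\frac32,2)$.

We do not decide higher regularity for the Pucci operator, which is not smooth at infinity when $n\ge3$. We also do not prove the endpoint $C^{1,1/2}$ for all non-homogeneous $F$.

## 2. Preliminaries

We use the following known results.

**(K1)** [Fe, Theorem 1.1] The estimate in Theorem C(1) holds for some $\gamma=\gamma(n,\lambda,\Lambda)>0$. The two one-sided gradients agree off $\mathcal C$, hence on $\Gamma$, so $\ell_p$ is well defined and continuous in $p$.

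**(K2)** [RS, Theorem 1.1, Propositions 6.1 and 7.1] The regular set is open in $\Gamma$. Near a regular point, $\mathcal C$ is the subgraph of a $C^1$ function, after a rotation of $x'$.

**(K3)** [RS, Theorem 4.1; CFR, Theorem 1.1 and Lemma 2.2] Let $v\not\equiv0$ be a global solution with zero obstacle, $v(0)=0$, $\nabla v(0)=0$, and $|v|\le C(1+|x|)^\kappa$ for some $\kappa<2$. Then $v=U(e\cdot x',x_n)$, its contact set is $\{x_n=0,\ e\cdot x'\le0\}$, and $U$ is convex and nondecreasing in its first variable. If the operator is positively homogeneous, then for each $e$ such a $U$ exists, is unique up to a positive factor, and is homogeneous of degree $1+\alpha\in(1,2)$.

For the operator $F^*$ we call this $U$ the *profile*, normalized by $\sup_{B_1}|U|=1$. Its exponent $\alpha$ is $\alpha_F(e)$.

**(K4)** [CC, SS, W] Solutions of $F(D^2u)=0$ satisfy $C^{2,\gamma}$ estimates for some $\gamma>0$, in the interior and up to flat boundaries with smooth Dirichlet data. With $C^{1,1}$ data they satisfy $C^{1,\gamma}$ estimates for all $\gamma<1$. Directional derivatives satisfy the Pucci inequalities $\mathcal M^-u_e\le0\le\mathcal M^+u_e$ and $\mathcal M^-u_{ee}\le0$.

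We also use Schauder estimates, Harnack's inequality and Hopf's lemma.

Write $x=(z,s,t)\in\mathbb R^{n-2}\times\mathbb R\times\mathbb R$ and $y=(s,t)=r(\cos\theta,\sin\theta)$. The *slit* is $\Sigma=\{s\le0,\ t=0\}$, the *edge* is $\{r=0\}$, and $d=\operatorname{dist}(\cdot,\Sigma)$. The *cut space* is $X=\{r>0,\ |\theta|\le\pi\}$, where the two sides of the slit are distinguished. Regularity on $X$ means regularity up to each side of the slit, away from the edge.

**Lemma 2.1.** *The profile $U(s,t)$ is locally $C^{2,1}$ on $X$, and $h=U_s$ satisfies*

$$h\asymp r^{\alpha-1}d,\qquad h_s\asymp r^{\alpha-2}d,\qquad |\nabla h|\asymp r^{\alpha-1}.$$

*Proof.* By (K4), $U\in C^2(X)$. A first derivative of $U$ has the form $r^\alpha\phi(\theta)$ with $\phi\in C^1[-\pi,\pi]$. In polar coordinates, $\phi''$ occurs only in one diagonal entry of its Hessian. The Pucci inequalities therefore give $|\phi''|\le C$ in the viscosity sense, so $U$ is $C^{2,1}$.

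The functions $h$ and $h_s$ vanish on the slit, which gives the upper bounds. They are nonnegative, nontrivial supersolutions of $\mathcal M^-$, so the strong maximum principle and Hopf's lemma give their lower bounds. Finally, $\nabla h\ne0$ on the slit by Hopf's lemma, and elsewhere because $y\cdot\nabla h=\alpha h>0$. ∎

## 3. Proof of Theorem C

### 3.1. The exponent

Restrict $F^*$ to Hessians of functions of $(s,t)=(e\cdot x',x_n)$. The convex cone $\{F^*\le0\}$ then has the form

$$\{M_{22}+\Psi(M_{11},M_{12})\le0\},$$

with $\Psi$ convex and positively homogeneous. Put

$$\psi(m)=\Psi(1,m),\qquad Q(m)=m^2+\psi(m),\qquad q(m)=2m+\psi'(m).$$

Here $\psi$ is convex and globally Lipschitz, and $\psi'$ is its right derivative. We claim that

$$q^2<4Q. \tag{3}$$

Fix $m$, and let $b_1=\psi'(m)$ and $b_0=\psi(m)-mb_1$. The functional $b_0M_{11}+b_1M_{12}+M_{22}$ supports the cone, so it is negative in the interior of the cone. By ellipticity, this interior contains $-\xi\otimes\xi$ for all $\xi\ne0$. Hence $b_1^2<4b_0$. Since $q^2-4Q=b_1^2-4b_0$, this proves (3).

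We now work on the arc $y=(\cos\theta,\sin\theta)$, $|\theta|<\pi$, and denote $d/d\theta$ by a dot. By Lemma 2.1,

$$D^2U=K\begin{pmatrix}1&m\\ m&-\psi(m)\end{pmatrix},\qquad K=h_s>0,\quad m=\frac{h_t}{h_s},$$

with $K$ and $m$ locally Lipschitz in $\theta$. We regard $Q$ and $q$ as functions of $\theta$. Then $\dot Q=q\dot m$ almost everywhere, because $q$ is a subgradient.

Euler's identity $D^2U\,y=\alpha\nabla U$ gives $\nu:=s+mt=\alpha h/K>0$. Differentiating it gives

$$(D^2U)^{\boldsymbol\cdot}\,y=-(1-\alpha)D^2U\,\dot y.$$

The first row of this identity, and $m$ times the first row minus the second, read

$$\frac{\dot K}{K}\nu+\alpha\dot m\,t=-(1-\alpha)\dot\nu,\qquad \frac{\dot K}{K}Qt+\dot m\,(qt-\nu)=-(1-\alpha)Q\dot t.$$

Set $\omega=t/\nu$. Eliminating $\dot K/K$ gives the Riccati equation

$$(1-\alpha)Q\dot\omega=\dot m\,(1-q\omega+\alpha Q\omega^2). \tag{4}$$

Direct differentiation also gives $\dot\omega=\nu^{-2}-\dot m\omega^2$. Hence

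$$(1-\alpha)Q\nu^{-2}=\dot m\,(1-q\omega+Q\omega^2),$$

and (3) shows that $\dot m>0$ almost everywhere.

Let $Z=Q\omega-q$. By (4), $(1-\alpha)(Q\omega)^{\boldsymbol\cdot}=\dot m(1+\alpha\omega Z)$. With the integrating factor $I(\theta)=\exp\big(-\frac{\alpha}{1-\alpha}\int_0^\theta\omega\dot m\big)$, we obtain the identity of measures

$$d(IZ)=I\left[\frac{2\alpha-1}{1-\alpha}\,dm-d\big(\psi'(m)\big)\right]. \tag{5}$$

Both $m$ and $\psi'(m)$ are nondecreasing in $\theta$. So if $\alpha\le\frac12$, then $IZ$ is nonincreasing.

As $\theta\to\pm\pi$, Lemma 2.1 gives $m\to\pm\infty$ and $m\omega=th_t/(\alpha h)\to1/\alpha$. Also $Q/m^2\to1$ and $q/m\to2$. Therefore

$$Z/m\longrightarrow\frac1\alpha-2.$$

If $\alpha<\frac12$, then $IZ$ is negative near $-\pi$ and positive near $\pi$, a contradiction. Thus $\alpha\ge\frac12$.

If $\alpha=\frac12$, then at both ends $Z=o(|m|)$, and $I=O(1/|m|)$ because $m\omega\to2$. So the monotone function $IZ$ vanishes identically, and (5) shows that $\psi$ is affine. Conversely, suppose $\psi$ is affine. After a linear change of variables, $h$ is a positive homogeneous harmonic function in a slit plane, vanishing on the slit, so $\alpha=\frac12$.

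Finally, $\psi$ is affine exactly when its slopes at $\pm\infty$ agree, that is, when $\Psi(0,1)=-\Psi(0,-1)$. This is the condition in the theorem.

Assertion (2) now follows from the $C^{1,\alpha_F}$ regularity in [CFR, Theorem 1.4].

### 3.2. The uniform estimate

Fix $\gamma<\frac12$. We first show that no function $v$ as in (K3) satisfies $|v|\le C(1+|x|)^{1+\gamma}$, whatever the operator.

Suppose one does, and choose $\kappa\in(1+\gamma,\frac32)$. Since $R^{-\kappa}N(0,R)\to0$, there are $R_j\to\infty$ such that $R_j$ maximizes this quantity on $[R_j,\infty)$. The functions $v_{0,R_j}$ are bounded by $R^\kappa$ on $B_R$ for $R\ge1$. Their operators are $F_{\tau_j}$ with $\tau_j=N(0,R_j)/R_j^2\to0$. These converge to the directional derivative of $F$ at $0$, which is convex and positively homogeneous. By (K1) and (K3), a subsequence converges to a profile of degree at most $\kappa<\frac32$. This contradicts §3.1.

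The rest follows [RS, Corollary 7.3]. Normalize $\|u\|_\infty+\|\varphi\|_{C^{1,1}}\le1$. Let $\Theta(\rho_0)$ be the supremum of $\rho^{-1-\gamma}N(p,\rho)$ over all such $(F,\varphi,u)$, all $p\in\Gamma\cap B_{3/4}$ and all $\rho\in[\rho_0,\frac14]$. It is finite by (K1).

Suppose $\Theta(1/j)\to\infty$, and choose data attaining at least half of $\Theta(1/j)$. Then $\rho_j\to0$, the rescaled solutions are bounded by $2R^{1+\gamma}$ on $B_R$ for $1\le R\le1/(4\rho_j)$, and their obstacles tend to zero. By (K1), a subsequence converges to a function $v$ of the kind just excluded. Hence $N(p,\rho)\le C\rho^{1+\gamma}$.

This bound implies $|\nabla u(p)-\nabla u(p')|\le C|p-p'|^\gamma$ on $\Gamma\cap B_{3/4}$. In a ball disjoint from $\Gamma$, $u$ solves either the equation in the whole ball or a Dirichlet problem on each side. Applying (K4) to $u-\ell_p$ in $B_{|x-p|}(x)$, with $p\in\Gamma$ nearest to $x$, gives assertion (1). ∎

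## 4. Blow-ups with moving centers

In Sections 4 and 5, $\varphi$ is smooth and $0$ is a regular point. By (K2), we may assume that near $0$

$$\mathcal C=\{t=0,\ s\le g(z)\},\qquad g\in C^1,\quad g(0)=0,\quad\nabla g(0)=0.$$

Let $U$ be the profile for $e=e_s$, and let $1+\alpha$ be its degree. This section does not require smoothness of $F$.

**Proposition 4.1.** *As $(p,\rho)\to(0,0)$ with $p\in\Gamma$, we have $u_{p,\rho}\to U$ in $C^1_{\rm loc}$ of each closed half-space. For every $\varepsilon>0$ there is $C$ such that, for $|p|$ and $\rho$ small,*

$$C^{-1}\rho^{1+\alpha+\varepsilon}\le N(p,\rho)\le C\rho^{1+\alpha-\varepsilon}. \tag{6}$$

*Proof.* Choose $\kappa\in(1+\alpha,2)$ so that $A_j(p)=2^{j\kappa}N(p,2^{-j})$ is unbounded in $j$ when $p=0$. Call $(p,j)$ *good* if $A_j(p)\ge A_i(p)$ for $1\le i\le j$.

Consider good pairs with $p\to0$ and $\rho=2^{-j}\to0$. Then $|u_{p,\rho}|\le2^{i\kappa}$ on $B_{2^i}$ for $0\le i<j$, and $N(p,\rho)\ge c\rho^\kappa$. The rescaled obstacles therefore tend to $0$, and the rescaled operators tend to $F^*$. By (K1), subsequences converge. Every limit vanishes on $\Sigma$ and has norm one on $B_1$, so it equals $U$ by (K3).

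Since $\kappa>1+\alpha$, there is thus $\delta>0$ with the following property: if $(p,j)$ is good and $|p|+2^{-j}<\delta$, then $A_{j+1}(p)\ge A_j(p)$, so $(p,j+1)$ is good.

Choose $j_0$ with $2^{-j_0}<\delta/2$ and $A_{j_0}(0)>A_i(0)$ for all $i<j_0$. By continuity, $(p,j_0)$ is good for $p$ near $0$. Hence so is $(p,j)$ for every $j\ge j_0$. This proves convergence along dyadic radii, and homogeneity of $U$ extends it to all radii. In particular $N(p,\rho/2)/N(p,\rho)\to2^{-1-\alpha}$, and iteration gives (6). ∎

## 5. Proof of Theorem A

The homogeneity may vary along $\Gamma$, so we do not seek an expansion of $u$ in fixed powers. We estimate only derivatives along $\Gamma$, and allow an arbitrarily small loss in every exponent. The bootstrap is in the spirit of the higher order boundary Harnack inequalities of [DS1] and their tangential version in [Ku].

### 5.1. Flattening

Let $\mathcal O^\mu$ be the class of functions $f$, smooth on $X$ near $0$, such that for every $j\ge0$ and $\varepsilon>0$,

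$$|D^jf|\le Cr^{\mu-j-\varepsilon}$$

in some neighborhood of $0$. Both $C$ and the neighborhood may depend on $j$ and $\varepsilon$. Orders add under multiplication, and differentiation lowers the order by one. Integration along circles around the edge gives

$$f=0\text{ on }\Sigma,\quad\nabla f\in\mathcal O^{\mu-1}\quad\Longrightarrow\quad f\in\mathcal O^\mu. \tag{7}$$

Similarly, write $f(z)\in C^{1-}$ if, for every $\varepsilon>0$, $f$ is $C^{0,1-\varepsilon}$ in some neighborhood of $0$.

Fix a mollifier $\chi$ supported in the unit ball of $\mathbb R^{n-2}$, and set

$$Ef(z,y)=\int f(z-r\zeta)\chi(\zeta)\,d\zeta.$$

The operator $E$ commutes with $\partial_z$, and $|D^jEf|\le C_jr^{-j}\operatorname{osc}_{B_r(z)}f$ for $j\ge1$. In particular,

$$f\in C^{1-}\quad\Longrightarrow\quad Ef,\ \nabla Ef\in\mathcal O^0. \tag{8}$$

Put $G=Eg$ and $\Phi(x)=x+G(x)e_s$. For each $j\ge1$, $r^{j-1}D^jG\to0$ as $x\to0$. Thus $\Phi$ is bi-Lipschitz near $0$ and a smooth diffeomorphism off the edge. It maps the edge to $\Gamma$ and $\Sigma$ to $\mathcal C$. Define

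$$w=u-\varphi,\qquad W=w\circ\Phi,\qquad H=w_s\circ\Phi,\qquad M=(D^2u)\circ\Phi.$$

Both $W$ and $H$ vanish on $\Sigma$. With $J=D\Phi$, the chain rule gives

$$H=\frac{W_s}{1+G_s},\qquad M=J^{-T}\big(D^2W-H\,D^2G\big)J^{-1}+(D^2\varphi)\circ\Phi. \tag{9}$$

The linearized operator and its model are

$$\mathcal Lf=\big[F_{ij}(D^2u)\,\partial_{ij}(f\circ\Phi^{-1})\big]\circ\Phi=a^{ij}f_{ij}+bf_s,\qquad L_0=a_0^{ij}(y)\partial_{ij},$$

where $a_0=DF^*(D^2U)$. From now on $p=(z,0)$ denotes an edge point, and $\hat p=\Phi(p)$.

**Lemma 5.1.**

(a) *As $(p,\rho)\to(0,0)$, $\rho N(\hat p,\rho)^{-1}H(p+\rho\,\cdot)\to h$ locally uniformly. For every $\varepsilon>0$, $H(z,s,0)\ge cs^{\alpha+\varepsilon}$ when $|z|$ and $s>0$ are small.*

(b) *We have $H\in\mathcal O^\alpha$, $\ M,D^2W\in\mathcal O^{\alpha-1}$, and $D^jF(M)\in\mathcal O^{(j-1)(1-\alpha)}$ for $j\ge1$.*

(c) *The matrix $a_0$ is smooth on $X$ and homogeneous of degree zero. For each $j\ge0$, $r^jD^j(a-a_0)\to0$ and $r^{j+1}D^jb\to0$ as $x\to0$.*

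(d) *We have $\mathcal Lt=0$, $\ \mathcal LH\in\mathcal O^0$, and $L_0U=L_0h=0$.*

*Proof.* On a fixed compact subset of $X$, the contact set of $u_{\hat p,\rho}$ coincides with $\Sigma$ once $(p,\rho)$ is small. By (K4) and Proposition 4.1, $u_{\hat p,\rho}$ is bounded in $C^{2,\gamma}$ there and converges to $U$ in $C^2$.

Since $D^2U\ne0$ by Lemma 2.1, these Hessians eventually lie in a compact subset of $\mathcal K$. On such sets, the operators $F_\tau$ with $\tau=N(\hat p,\rho)/\rho^2\to\infty$ are bounded in every $C^j$, and so converge smoothly to $F^*$. Schauder estimates now give $u_{\hat p,\rho}\to U$ in $C^\infty_{\rm loc}(X)$.

Also, $\rho^{-1}(\Phi(p+\rho\,\cdot)-\hat p)$ tends to the identity locally uniformly, and smoothly off the edge. Together with Proposition 4.1 this gives (a). To estimate at a point $(z,y)$, take $p=(z,0)$ and $\rho=|y|$. Scaling back and using (6) and (9) gives (b) and (c).

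For (d), $\mathcal Lt=0$ because $\Phi$ preserves $t$. Differentiating the equations for $u$ and $U$ gives $\mathcal LH=-F_{ij}(M)\,\varphi_{ijs}\circ\Phi$ and $L_0h=0$. Euler's identity for $F^*$ gives $L_0U=0$. ∎

### 5.2. Linear theory

Let $\mathcal L_{p,\rho}=a^{ij}(p+\rho x)\partial_{ij}+\rho\, b(p+\rho x)\partial_s$.

**Lemma 5.2.** *Let $0<\sigma<\alpha$. Let $L=L_0$, or $L=\mathcal L_{p,\rho}$ with $(p,\rho)$ small. Suppose that $f\in C(\overline{B_1})$ vanishes on $\Sigma$, $|f|\le1$, and $|Lf|\le r^{\sigma-2}$ off $\Sigma$. Then $|f|\le Cr^\sigma$ in $B_{1/2}$.*

*Proof.* Let $k=h+\eta r^\alpha$ and $\phi=k^{\sigma/\alpha}$. Then

$$L_0\phi=\frac\sigma\alpha\,k^{\sigma/\alpha-2}\Big[\eta k\,L_0r^\alpha-\Big(1-\frac\sigma\alpha\Big)a_0^{ij}k_ik_j\Big].$$

Since $|\nabla h|\asymp r^{\alpha-1}$, a small fixed $\eta>0$ gives $\phi\asymp r^\sigma$ and $L_0\phi\le-2cr^{\sigma-2}$. By Lemma 5.1(c), $L\phi\le-cr^{\sigma-2}$. For $|z_0|\le\frac12$, compare $\pm f$ with $C\phi+4|x-(z_0,0)|^2$ in $B_1\setminus\Sigma$, and evaluate at $z=z_0$. ∎

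**Lemma 5.3.** *Suppose that $f\in C(\mathbb R^n)$ vanishes on $\Sigma$, solves $L_0f=0$ off $\Sigma$, and satisfies $|f|\le C(1+|x|)^\mu$ with $1<\mu<1+\alpha$. Then $f\in\operatorname{span}\{h,t\}$.*

*Proof.* **Reduction to two variables.** Fix $\sigma\in(\mu-1,\alpha)$. Lemma 5.2 and gradient estimates at scale $r$ give

$$|f(z+\zeta,y)-f(z,y)|\le C(|\zeta|/R)^\sigma\sup_{B_{8R}}|f|\qquad\text{in }B_R,\text{ for }|\zeta|\le R.$$

Differences in $z$ solve the same problem, and each one lowers the growth exponent by $\sigma$. So all differences of sufficiently high order vanish, and $f$ is a polynomial in $z$. By the growth bound, $f=f_0(y)+z\cdot f_1(y)$ with $|f_1|\le C(1+r)^{\mu-1}$. The components of $f_1$ are differences of $f$, so Lemma 5.2 on large balls gives $f_1=0$.

**Behavior at the origin.** Now $f=f(y)$. It is smooth on $X$, and $f/h$ is continuous on $X$. By the maximum principle, $m(\rho)=\min_{\partial B_\rho}f/h$ is bounded and nondecreasing as $\rho\downarrow0$. Let $c$ be its limit. Apply Harnack's inequality, in the interior and at the flat sides of the slit, to $f-m(2\rho)h\ge0$. This gives

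$$\max_{\partial B_\rho}f/h-m(2\rho)\le C\big(m(\rho)-m(2\rho)\big)\to0.$$

After subtracting $ch$, we may therefore assume $f=o(r^\alpha)$ as $r\to0$.

**Conclusion.** Schauder estimates give $|D^2f|=o(r^{\alpha-2})$ as $r\to0$, and $|D^2f|=O(r^{\mu-2})=o(r^{\alpha-1})$ as $r\to\infty$. Since $f_s=0$ on the slit, Lemma 2.1 shows that for every $\eta>0$,

$$|f_s|\le\eta\,(h+h_s) \tag{10}$$

on all sufficiently small and all sufficiently large circles.

We now use the classical divergence structure of planar equations, as in [CFR]. Divide the equations $L_0f=L_0U=L_0h=0$ by $a_0^{tt}$ and differentiate in $s$. We find that $f_s$, $h$ and $h_s$ all solve

$$\partial_s\Big(\frac{a_0^{ss}v_s+2a_0^{st}v_t}{a_0^{tt}}\Big)+v_{tt}=0.$$

This elliptic equation has no zeroth order term, so the maximum principle on slit annuli gives (10) everywhere. Hence $f_s=0$. Then $f$ depends only on $t$, and the equation in $\{s>0\}$ shows that it is a multiple of $t$. ∎

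**Proposition 5.4.** *Suppose that $v\in\mathcal O^\alpha$ vanishes on $\Sigma$ and $\mathcal Lv\in\mathcal O^{\alpha-1}$. Then $(v/H)(z,s,0)$ converges as $s\downarrow0$, uniformly near $z=0$, to a function $c\in C^{1-}$. Moreover,*

$$D^2(v-H\,Ec)\in\mathcal O^{\alpha-1}.$$

*Proof.* Fix a small $\varepsilon>0$ and put $\mu=1+\alpha-2\varepsilon>1$. Let $P_{p,\rho}=c_{p,\rho}H+c'_{p,\rho}t$ be a best approximation to $v$ from $\operatorname{span}\{H,t\}$ in $L^\infty(B_\rho(p))$, and let $\mathcal E(p,\rho)$ be its error. Evaluating at $(z,\rho,0)$ gives, for all constants $c,c'$,

$$|c|\le C\rho^{-\alpha-\varepsilon}\|cH+c't\|_{L^\infty(B_\rho(p))}. \tag{11}$$

In particular $|c_{p,\rho}|\le C\rho^{-2\varepsilon}$.

**Claim.** For some large integer $m$ the following holds. If $|p|\le1/m$, $\rho\le4^{-m}$, $A\ge1$, and $\mathcal E(p,2^i\rho)\le A(2^i\rho)^\mu$ for $1\le i\le m$, then $\mathcal E(p,\rho)\le A\rho^\mu$.

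Suppose not, and take counterexamples $p_m,\rho_m,A_m$. Set

$$f_m(x)=\frac{(v-P_{p_m,2\rho_m})(p_m+\rho_mx)}{A_m\rho_m^\mu}.$$

Let $H_m\to h$ be the rescalings from Lemma 5.1(a), and let $V_m=\operatorname{span}\{H_m,t\}$ and $V=\operatorname{span}\{h,t\}$. In the supremum norm,

$$\|f_m\|_{B_2}\le2^\mu,\qquad\operatorname{dist}_{B_1}(f_m,V_m)>1,\qquad\operatorname{dist}_{B_{2^i}}(f_m,V_m)\le2^{i\mu}\quad(1\le i\le m).$$

For fixed $i$, the element of $V_m$ realizing the last distance is bounded on $B_2$. Its coefficients are bounded, since $h$ and $t$ are linearly independent. Thus the $f_m$ are locally uniformly bounded. By Lemma 5.1(d),

$$|\mathcal L_{p_m,\rho_m}f_m|\le C\big(\rho_m^\varepsilon\, r^{\alpha-1-\varepsilon}+\rho_m^{1-\alpha}\big).$$

Lemma 5.2 gives equicontinuity at the edge, and standard estimates give it elsewhere. A subsequence converges locally uniformly to a function $f$ with $f=0$ on $\Sigma$, $L_0f=0$ off $\Sigma$, and $\operatorname{dist}_{B_1}(f,V)\ge1$.

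There are also $P_i\in V$ with $\|f-P_i\|_{B_{2^i}}\le2^{i\mu}$. By homogeneity, $\|P\|_{B_{R'}}\le C(R'/R)\|P\|_{B_R}$ for $P\in V$ and $R'\ge R$. Summing the differences $P_{i+1}-P_i$ and using $\mu>1$ gives $|f|\le C(1+|x|)^\mu$. Lemma 5.3 yields $f\in V$, a contradiction. The claim is proved.

Choose $A$ so large that $\mathcal E(p,\rho)\le A\rho^\mu$ for $|p|\le1/m$ and $4^{-m}\le\rho\le2^{-m}$. The claim extends this to all smaller $\rho$. By (11),

$$|c_{p,\rho}-c_{p',\rho'}|\le C\rho^{1-3\varepsilon}\quad\text{whenever }B_{\rho'}(p')\subset B_\rho(p)\text{ and }\rho'\ge\rho/2.$$

So $c_{p,\rho}$ converges to a function $c(z)$ of class $C^{0,1-3\varepsilon}$ near $0$, and

$$|c_{p,\rho}-c(z)|+|c_{p,\rho}-(v/H)(z,\rho,0)|\le C\rho^{1-3\varepsilon}.$$

In particular $c$ does not depend on $\varepsilon$, and hence $c\in C^{1-}$.

Finally, fix $x=(z,y)$ and $p=(z,0)$, and regard $\bar c=c_{p,2r}$ as a constant. Let $j\ge2$ and let $x$ be close to $0$. Schauder estimates for $v-P_{p,2r}$ at scale $r$, and the bounds for $E$, give

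$$|D^j(v-\bar cH)(x)|\le Cr^{\mu-j},\qquad\big|D^j\big((Ec-\bar c)H\big)(x)\big|\le Cr^{1+\alpha-4\varepsilon-j}.$$

Since $\varepsilon$ is arbitrary, the proposition follows. ∎

### 5.3. The induction

Let $\partial^\beta$ denote derivatives in $z$ only. We prove, for every $k\ge0$:

$$(\mathrm I_k)\qquad g\in C^k\text{ near }0,\qquad\partial^\beta g\in C^{1-}\ \text{ and }\ D^2\partial^\beta W\in\mathcal O^{\alpha-1}\quad\text{for }|\beta|\le k.$$

Statement $(\mathrm I_0)$ follows from (K2) and Lemma 5.1. Assume $(\mathrm I_k)$. By (7), (8) and (9), for $|\beta|\le k$,

$$\partial^\beta G,\ \nabla\partial^\beta G\in\mathcal O^0,\qquad\nabla_{z,s}\partial^\beta W,\ \partial^\beta H\in\mathcal O^\alpha,\qquad\partial^\beta M\in\mathcal O^{\alpha-1}. \tag{12}$$

Now let $|\beta|=k+1$, and introduce Alinhac's good unknown [Al]

$$v=\partial^\beta W-H\,\partial^\beta G.$$

It vanishes on $\Sigma$, and $v\in\mathcal O^\alpha$ by (12).

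**The equation for $v$.** By (9), $M$ is the sum of $(D^2\varphi)\circ\Phi$ and terms of the forms $f(\nabla G)D^2W$ and $f(\nabla G)W_sD^2G$, with $f$ smooth. Apply $\partial^\beta$.

The terms in which all $k+1$ derivatives fall on a single occurrence of $W$ or $G$ form the linearization of (9) in the direction $(\dot W,\dot G)=(\partial^\beta W,\partial^\beta G)$. Every other term lies in $\mathcal O^{\alpha-1}$, by $(\mathrm I_k)$ and (12).

To compute the linearization, note that varying $(W,G)$ changes $w=W\circ\Phi^{-1}$ at the rate $(\dot W-H\dot G)\circ\Phi^{-1}$, and changes $\Phi$ at the rate $\dot Ge_s$. Therefore

$$\partial^\beta M=\big[D^2(v\circ\Phi^{-1})\big]\circ\Phi+\partial^\beta G\,(D^2u_s)\circ\Phi\quad\text{modulo }\mathcal O^{\alpha-1}.$$

Since $F_{ij}(D^2u)\,\partial_{ij}u_s=0$, it follows that $DF(M)[\partial^\beta M]-\mathcal Lv\in\mathcal O^{\alpha-1}$.

On the other hand, differentiating $F(M)=0$ expresses $DF(M)[\partial^\beta M]$ as a linear combination of terms

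$$D^jF(M)[\partial^{\beta_1}M,\dots,\partial^{\beta_j}M],\qquad j\ge2,\quad1\le|\beta_i|\le k.$$

By Lemma 5.1(b) and (12), each has order $(j-1)(1-\alpha)+j(\alpha-1)=\alpha-1$. Hence $\mathcal Lv\in\mathcal O^{\alpha-1}$. Let $c\in C^{1-}$ be given by Proposition 5.4.

**Identification of $c$.** We show that $\partial^\beta g=-c$.

If $k=0$, then $v/H=(w_{z_i}/w_s)\circ\Phi$ for some $i$. Apply Proposition 4.1 at the regular point $(z,g(z),0)$, where the normal is parallel to $(-\nabla g,1)$. It shows that this quotient tends to $-g_{z_i}(z)$ along $(z,s,0)$ as $s\downarrow0$.

If $k\ge1$, write $\partial^\beta=\partial_{z_i}\partial^{\beta'}$. On $\{t=0,\ s>0\}$,

$$\frac vH=\partial_{z_i}\Big(\frac{\partial^{\beta'}W}{H}\Big)+\frac{\partial^{\beta'}W\,\partial_{z_i}H}{H^2}-\partial^\beta G. \tag{13}$$

By (12), both $\partial^{\beta'}W$ and its $s$-derivative lie in $\mathcal O^\alpha$. Integrating from the edge gives $|\partial^{\beta'}W|\le Cs^{1+\alpha-\varepsilon}$. Also $H\ge C^{-1}s^{\alpha+\varepsilon}$ and $|\partial_{z_i}H|\le Cs^{\alpha-\varepsilon}$. So the first two terms on the right of (13) tend to zero as distributions in $z$ when $s\downarrow0$. The last tends to $-\partial^\beta g$, and again $\partial^\beta g=-c$.

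Thus $g\in C^{k+1}$ near $0$, with $\partial^\beta g\in C^{1-}$. Moreover $\partial^\beta W=v-H\,Ec$, so Proposition 5.4 gives $D^2\partial^\beta W\in\mathcal O^{\alpha-1}$. This proves $(\mathrm I_{k+1})$.

For every $k$, each regular point therefore has a neighborhood in which $\Gamma$ is $C^k$. Hence the regular set is a $C^\infty$ manifold. ∎

## 6. Proof of Theorem B

Now $x=(z,s,t)\in\mathbb R^3$ and $F$ is given by (2). The choice $\sigma=(1,1,1)$ gives the linear operator

$$L=\Delta+2a(\partial_{zs}+\partial_{zt}+\partial_{st}).$$

It attains the maximum in (2) whenever all mixed second derivatives are nonnegative. Let $D=(0,4)\times(-1,4)\times(0,1)$, and define

$$\underline v=-t+\tfrac12\big[(z-2)_+^2+(s-2)_+^2-(1-t)^2\big]_+,\qquad\overline v=\tfrac14(z^2+s_+^2)-\tfrac12t^2.$$

Note that $\underline v\le\overline v$ in $D$.

**Lemma 6.1.** *There is a solution $u$ of the thin obstacle problem for $F$, with zero obstacle, in $(-4,4)\times(-1,4)\times(-1,1)$. It is even in $z$ and in $t$, and in $D$ it satisfies*

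$$Lu=0,\qquad u_z,\,u_s\ge0,\qquad u_{zs},\,u_{zt},\,u_{st}\ge0,\qquad\underline v\le u\le\overline v.$$

*Proof.* **The scheme.** Let $1/\delta$ be a large integer and let $D_\delta=D\cap\delta(\mathbb Z+\frac12)^3$. Extend a function $v$ on $D_\delta$ to one more layer of lattice points by

$$\tilde v(x)=v(\Pi x)+\delta\big(2\cdot\mathbf 1_{z>4}+2\cdot\mathbf 1_{s>4}-\mathbf 1_{t>1}\big),$$

where $\Pi$ is the coordinatewise projection onto $D_\delta$. Put $\Delta_\xi f(x)=f(x+\delta\xi)+f(x-\delta\xi)-2f(x)$ and

$$A_\sigma f=f+\frac16\Big[(1-a)\sum_{i=1}^3\Delta_{e_i}f+a\,\Delta_\sigma f\Big],\qquad A=A_{(1,1,1)}.$$

Each $A_\sigma$ is a convex combination of translations. Define $Tv=\max\{A\tilde v,-\delta/2\}$ on the bottom layer $t=\delta/2$, and $Tv=A\tilde v$ elsewhere. The map $T$ is continuous and order preserving.

**Barriers.** For a sum of functions of one variable, $Af-f=\frac16\sum_i\Delta_{e_i}f$. The extension of $\overline v$ agrees with its formula, and $\overline v\ge-t$. Hence $T\overline v\le\overline v$.

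Next, $\underline v=\max\{-t,P\}$ with $P=\frac12[(z-2)_+^2+(s-2)_+^2-1-t^2]$. We have $T(-t)=-t$, and the extension of $P$ agrees with its formula. At a grid point where $P>-t$, either $\max\{z,s\}\ge2+3\delta/2$, or $z=s=2+\delta/2$. In both cases $\Delta_{e_1}P+\Delta_{e_2}P\ge\delta^2=-\Delta_{e_3}P$, so $AP\ge P$. Hence $T\underline v\ge\underline v$.

**An invariant class.** Let $\mathcal A$ consist of the functions $v$ on $D_\delta$ such that:

- $\underline v\le v\le\overline v$;
- the forward difference quotients lie in $[0,2]$ in the directions $z$ and $s$, and in $[-1,0]$ in the direction $t$;
- $v$ is supermodular, that is, all mixed second differences are nonnegative.

A convex nondecreasing function of a nondecreasing supermodular function is supermodular. It follows that $\underline v\in\mathcal A$.

We check that $T\mathcal A\subset\mathcal A$. The first property follows from the barriers. The other two are preserved by $v\mapsto\tilde v$ and by $A$, so only the truncation on the bottom layer needs attention.

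Truncation preserves monotonicity and supermodularity within that layer. It can only decrease the $z$- and $s$-differences there, so their upper bounds persist, and the mixed differences involving $t$ remain nonnegative. It can only decrease the $t$-difference quotient. This quotient remains at least $-1$, because $Tv=-t$ where the truncation acts and $Tv\ge-t$ everywhere.

Thus $T^j\underline v$ increases to a fixed point $v_\delta\in\mathcal A$.

**The limit.** Supermodularity gives $f(x\vee\bar x)+f(x\wedge\bar x)\ge f(x)+f(\bar x)$ for $f=\tilde v_\delta$, where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. Hence $A\tilde v_\delta\ge A_\sigma\tilde v_\delta$ for every $\sigma$.

Reflect $v_\delta$ evenly in $z$ and $t$. This agrees with $\tilde v_\delta$ across the faces $z=0$ and $t=0$. By symmetry, away from the boundary of the reflected box,

$$\max_\sigma A_\sigma v_\delta\le v_\delta,$$

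with equality unless $|t|=\delta/2$ and $v_\delta=-\delta/2$.

The $v_\delta$ are uniformly bounded and uniformly Lipschitz, so a subsequence converges uniformly to a function $u$. The scheme is monotone, and $6\delta^{-2}(\max_\sigma A_\sigma\phi-\phi)\to F(D^2\phi)$ for smooth $\phi$. Evaluating at the discrete extrema of $v_\delta-\phi$, as in [BS], shows that $u$ is a viscosity solution of the thin obstacle problem. In the same way $Lu=0$ in $D$. The remaining inequalities pass to the limit. ∎

By the barriers, $u(0,0,0)=0$, while $u(z,s,0)>0$ if $z>3$ or $s>3$. Translate in $s$ so that the largest zero of $s\mapsto u(0,s,0)$ is $0$. Then $0\in\Gamma$, and $\mathcal C\subset\{s\le0\}$ by monotonicity. The strong maximum principle gives $u_s>0$ off $\mathcal C$ and $u_z>0$ in $\{z>0\}\setminus\mathcal C$.

**Step 1: two planar supersolutions.** Let $L_2=\partial_{11}+2a\partial_{12}+\partial_{22}$. We claim that

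$$L_2\big[u_z(z,s,0)\big]\le0\quad(z,s>0),\qquad L_2\big[u_s(0,s,t)\big]\le0\quad(t>0). \tag{14}$$

By (K4), $u$ is $C^2$ off $\mathcal C$. On the face $\{t=0,\ z,s>0\}$, evenness gives $u_t=0$. Since $Lu_t=0$ for $t>0$, the function $u_t$, and hence $u$, is smooth up to this face from above. On the face the equation reads $L_2u=-u_{tt}$, so $L_2u_z=-\partial_tu_{zt}$. This is nonpositive, because $u_{zt}$ is nonnegative and vanishes on the face. The second inequality is proved in the same way on the face $z=0$.

The map $(\xi_1,\xi_2)\mapsto\big((\xi_1-a\xi_2)/\sqrt{1-a^2},\,\xi_2\big)$ transforms $L_2$ into $\Delta$. Let $(R,\vartheta)$ be polar coordinates in the image. The upper half-plane is preserved, and the first quadrant becomes the sector $0<\vartheta<\pi\alpha$. A direct computation shows that, for $\mu>0$,

$$\partial_{\xi_2}\big[R^\mu\sin(\vartheta_0-\mu\vartheta)\big]\ \text{ has the sign of }\sin(\vartheta_0-\pi\alpha)\text{ on }\{\vartheta=0\}. \tag{15}$$

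**Step 2: the origin is regular, with exponent $\alpha$.** Choose $\alpha'$ and $\vartheta_0$ with $\pi\alpha<\vartheta_0<\pi\alpha'<\pi$. Compare $u_s(0,s,t)$ with $cR^{\alpha'}\sin(\vartheta_0-\alpha'\vartheta)$ on the sector $0<\vartheta<\vartheta_0/\alpha'$, cut off at a small fixed radius.

The closed arc avoids $\mathcal C$, so the barrier lies below $u_s$ on it when $c$ is small. The barrier vanishes on the side $\vartheta=\vartheta_0/\alpha'$. On the side $\vartheta=0$, its $t$-derivative is positive by (15), while $u_{st}=0$. By (14) and the maximum principle, $u_s(0,s,0)\ge cs^{\alpha'}$. Since $\alpha'<1$, the origin is regular.

The normal at $0$ is $e_s$, because $\mathcal C\subset\{s\le0\}$. So $\mathcal C=\{t=0,\ s\le g(z)\}$ near $0$, with $g\in C^1$ and $g(0)=g'(0)=0$.

The profile $U=\lim u_{0,\rho}$ is even in $t$ and solves $L_2U=0$ for $t>0$. If its degree is $1+\alpha_0$, then $U_s=cR^{\alpha_0}\sin(\alpha_0\pi-\alpha_0\vartheta)$. The condition $U_{st}=0$ on $\vartheta=0$ and (15) force $\alpha_0=\alpha$. Proposition 4.1 now gives

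$$0\le u_s\le C_\varepsilon\rho^{\alpha-\varepsilon}\quad\text{in }B_{3\rho}. \tag{16}$$

**Step 3: a lower bound for $u_z$.** Let $\mu>1/\alpha$. Take the sector of opening $\pi/\mu<\pi\alpha$ with the same bisector as $\{0<\vartheta<\pi\alpha\}$, cut off at a small fixed radius. The function $u_z(z,s,0)$ is positive on its closed arc. By (14), it lies above a small multiple of $R^\mu\cos\big(\mu(\vartheta-\pi\alpha/2)\big)$. Hence

$$u_z(\rho,\rho,0)\ge c\rho^\mu. \tag{17}$$

**Step 4: the slope of the free boundary.** We use the comparison argument of [ACS, Lemma 5]. Choose $C_0$ so that $|x'|^2-C_0t^2$ is a supersolution of $\mathcal M^+$, and choose $\eta>0$ with $C_0\eta^2=1/32$.

For small $\rho>0$, let $p=(\rho,g(\rho),0)$ and $x_0\in B_{\rho/4}(p)\cap\{t=0\}$. Consider the cylinder

$$\mathcal Z=\{|x'-x_0'|<\rho/4,\ |t|<\eta\rho\}\subset\{z>\rho/2\}.$$

By (17) and a Harnack chain, $u_z\ge c_1\rho^\mu$ on its top and bottom, with $c_1$ independent of $\rho$. By (16), we can choose $k=c_2\rho^{\mu-\alpha+\varepsilon}$, with $c_2>0$ fixed, so that $ku_s\le c_1\rho^\mu/32$ in $\mathcal Z$. Then

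$$u_z-ku_s+c_1\rho^{\mu-2}\big(|x'-x_0'|^2-C_0t^2\big)$$

is a supersolution of $\mathcal M^-$ in $\mathcal Z\setminus\mathcal C$, and it is nonnegative on $\partial\mathcal Z$ and on $\mathcal C$. So it is nonnegative at $x_0$.

Thus $u(\cdot,\cdot,0)$ is nondecreasing in the direction $(1,-k)$ near $p$. Hence $p-l(1,-k,0)\in\mathcal C$ for small $l>0$, which gives

$$g'(\rho)\le-c_2\,\rho^{\mu-\alpha+\varepsilon}.$$

Since $g'(0)=0$, and $\mu>1/\alpha$ and $\varepsilon>0$ are arbitrary, $g$ is not $C^{1,\gamma}$ near $0$ for any $\gamma>\frac1\alpha-\alpha$. ∎

## References

Numbered statements in [CFR], [Fe] and [RS] refer to the arXiv versions.

[ACS] I. Athanasopoulos, L. Caffarelli, S. Salsa, *The structure of the free boundary for lower dimensional obstacle problems*, Amer. J. Math. 130 (2008).

[Al] S. Alinhac, *Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels*, Comm. Partial Differential Equations 14 (1989).

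[BS] G. Barles, P. Souganidis, *Convergence of approximation schemes for fully nonlinear second order equations*, Asymptotic Anal. 4 (1991).

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS Colloquium Publications 43, 1995.

[CFR] M. Colombo, X. Fernández-Real, X. Ros-Oton, *Optimal regularity for the fully nonlinear thin obstacle problem*, arXiv:2112.05458.

[DS1] D. De Silva, O. Savin, *Boundary Harnack estimates in slit domains and applications to thin free boundary problems*, Rev. Mat. Iberoam. 32 (2016).

[DS2] D. De Silva, O. Savin, *A short proof of boundary Harnack principle*, J. Differential Equations 269 (2020).

[Fe] X. Fernández-Real, *$C^{1,\alpha}$ estimates for the fully nonlinear Signorini problem*, Calc. Var. Partial Differential Equations 55 (2016); arXiv:1603.04185.

[KPS] H. Koch, A. Petrosyan, W. Shi, *Higher regularity of the free boundary in the elliptic Signorini problem*, Nonlinear Anal. 126 (2015).

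[Ku] T. Kukuljan, *The fractional obstacle problem with drift: higher regularity of free boundaries*, arXiv:2011.09343.

[MS] E. Milakis, L. Silvestre, *Regularity for the nonlinear Signorini problem*, Adv. Math. 217 (2008).

[RS] X. Ros-Oton, J. Serra, *The structure of the free boundary in the fully nonlinear thin obstacle problem*, Adv. Math. 316 (2017); arXiv:1603.09292.

[RT] X. Ros-Oton, C. Torres-Latorre, *New boundary Harnack inequalities with right hand side*, J. Differential Equations 288 (2021); arXiv:2010.01064.

[SS] L. Silvestre, B. Sirakov, *Boundary regularity for viscosity solutions of fully nonlinear elliptic equations*, Comm. Partial Differential Equations 39 (2014).

[W] N. Winter, *$W^{2,p}$ and $W^{1,p}$-estimates at the boundary for solutions of fully nonlinear, uniformly elliptic equations*, Z. Anal. Anwend. 28 (2009).
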